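\documentclass{amsart}

\usepackage[centertags]{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\ks}{\mathrm{h}_{\mathrm{KS}}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The recognition of Bernoulli factors]{Generating partitions and the recognition of Bernoulli factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bernoulli shift, factor of i.i.d., generating partition, Ornstein theory, free group, f-invariant, complete analytic set}

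\begin{abstract}
We prove that if a countable group has a non-abelian free subgroup, then its two-valued stationary processes which are factors of Bernoulli shifts form a complete analytic set. So, in contrast with Ornstein's theory for amenable groups, no Borel condition on the distribution of a finite generating partition characterizes the factors of Bernoulli shifts.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countable group. For a standard probability space $L$, the \emph{Bernoulli shift} with base $L$ is the product space $L^G$ with the action $(g \cdot x)(h) = x(g^{-1} h)$. A probability measure preserving action is a \emph{Bernoulli factor}, or a \emph{factor of i.i.d.}, if it is the image of a Bernoulli shift under an equivariant measure preserving map. A partition whose pieces are labeled by a finite set $L$ gives each point a name in $L^G$, and the distribution of these names is a shift-invariant measure. When the partition is generating, this measure determines the action up to isomorphism. We write $\Prob_G(2^G)$ for the compact metrizable space of invariant Borel probability measures on $2^G = \{0,1\}^G$.

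For $G = \Z$, Ornstein theory explains how to tell from the distribution of a generator whether an action is a Bernoulli factor. The Bernoulli factors are precisely the finitely determined processes, or equivalently the very weak Bernoulli processes, and each is isomorphic to a Bernoulli shift \cite{O70, OW74}. These criteria refer only to finite-dimensional distributions and can be checked without producing a factor map. Ornstein and Weiss extended the theory to amenable groups \cite{OW87}. For all amenable groups, the Bernoulli factors form a Borel subset of $\Prob_G(2^G)$.

Following Bowen's discovery of f-invariant entropy and sofic entropy \cite{B10a, B10b}, much of the classical theory of generators was carried over to arbitrary countable groups. Seward showed that an ergodic action with a generator of finite Shannon entropy has a finite generator \cite{S15}. He went on to prove general forms of Krieger's generator theorem \cite{S19}, Sinai's factor theorem \cite{S20}, and Ornstein's isomorphism theorem \cite{S22}. The recognition of Bernoulli factors has remained a separate problem for each example, even over free groups; see \cite{L17, B20}. There are necessary conditions, such as entropy inequalities \cite{B10c, BS18} and decay of correlations \cite{BSV15}. There are constructions of factor maps, which recently settled the cases of the free Ising model on trees \cite{NSZ22, OA26a} and the free uniform spanning forest \cite{OA26b}. Bowen showed that the classical criteria cannot be kept as they are, because over free groups the Bernoulli factors are not closed in Ornstein's $\bar{d}$-metric \cite{B16}. This leaves the question of whether some other criterion can replace them.

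We show that none can. Write $2^{<\omega}$ for the set of finite binary words, and give the collection of its subsets the product topology.

\begin{thm} \label{INTRO THM}
Let $G$ be a countable group with a non-abelian free subgroup. There is a continuous map $S \mapsto \mu_S$ from the subsets of $2^{<\omega}$ to $\Prob_G(2^G)$ such that every $\mu_S$ is a $\bar{d}$-limit of Bernoulli factors, and $\mu_S$ is a Bernoulli factor if and only if some infinite binary sequence has infinitely many initial segments in $S$. Consequently the Bernoulli factors form a complete analytic subset of $\Prob_G(2^G)$. In particular, this set is not Borel.
\end{thm}

A condition obtained from inequalities among finite-dimensional distributions by quantifying over countable sets defines a Borel set. So no such condition, however many quantifiers it has, is both necessary and sufficient for being a Bernoulli factor. The definition, which asserts the existence of a measurable map, already has the least possible descriptive complexity.

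The theorem is in the spirit of the result of Foreman, Rudolph, and Weiss that isomorphism of ergodic transformations is not a Borel relation \cite{FRW11}. In that setting each individual isomorphism class is still Borel. Here the complexity occurs within a single class of a coarser relation. Recall that two actions are \emph{weakly isomorphic} if each is a factor of the other.

\begin{cor} \label{INTRO WEAK}
Let $G$ be a countable group with a non-abelian free subgroup. The set of $\mu \in \Prob_G(2^G)$ which are weakly isomorphic to the uniform Bernoulli shift $2^G$ is complete analytic.
\end{cor}

Call two actions \emph{stably isomorphic} if their direct products with the Bernoulli shift $[0,1]^G$ are isomorphic. Over an amenable group all Bernoulli factors are stably isomorphic.

\begin{cor} \label{INTRO STABLE}
Let $G$ be a countable group with a non-abelian free subgroup. The Bernoulli factors having a two-piece generator fall into uncountably many stable isomorphism classes. In particular, some of them are neither Bernoulli shifts nor direct factors of Bernoulli shifts.
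\end{cor}

Popa found non-Bernoulli factors of Bernoulli shifts for infinite groups with property (T) \cite{P06} (see also \cite{A16}). Bowen raised the corresponding question for free groups in \cite{B10c} and \cite[Section 7.1.1]{B20}.

We now describe the proof. Independent uniform labels in $\Z/k\Z$ on the directed edges of a forest can be manufactured as $x(\text{head}) - x(\text{tail}) + \theta$, where $x$ is an i.i.d.\ labeling of the vertices and $\theta$ is any constant. This is the mechanism of the Ornstein--Weiss example \cite{OW87}. We call $x$ a key for $\theta$. The distribution of the edge labels carries no trace of $\theta$, but we will see that a Bernoulli shift cannot hold keys for two values of $\theta$. Our processes contain such edge labels at infinitely many scales, together with solutions of certain linear equations. With suitable keys, each new system of equations can be solved by a very small change to the previous solution. Without them, the equations prevent the process from varying continuously as the underlying Bernoulli shift is resampled. So a Bernoulli shift which factors onto the process must hold keys at all large scales, and the corresponding constants $\theta$ spell out an infinite binary sequence.

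Several ingredients have earlier sources. Our estimates rest on Bowen's theorem that Bernoulli factors have non-negative f-invariant \cite{B10c}, and Lemma \ref{LEM PARITY} applies it to sparse sets in a manner close to \cite{CHV20}. The parity checks in that lemma are Gallager's \cite{G62}; such codes were brought into sofic entropy theory in \cite{ABS23}. Playing a resampling path against a forbidden distance is the overlap gap method of Gamarnik and Sudan \cite{GS17}, and is related to Popa's deformation arguments \cite{P06}. From cryptography we borrow additive secret sharing, and the idea of public data for which one can hold either of two keys but not both \cite{BM90}. The final passage to a finite alphabet rearranges data within orbits, as in \cite{S15}.

We do not know if Theorem \ref{INTRO THM} holds for non-amenable groups without free subgroups, or for processes invariant under the full automorphism group of a regular tree.

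\subsection*{Organization}
Section \ref{SEC CODES} develops the codes we use, and Section \ref{SEC KEYS} studies keys. We construct the measures $\mu_S$ and prove Theorem \ref{INTRO THM} in Section \ref{SEC PROOF}. The two corollaries are deduced in Section \ref{SEC COR}.

\section{Entropy inequalities and codes} \label{SEC CODES}

Until Theorem \ref{THM MAIN}, $G$ is the free group on two generators $a$ and $b$. All actions preserve a standard probability measure, usually denoted $\PP$, and null sets are ignored. Vector spaces are over the two-element field $\Z_2$.

An \emph{observable} on an action $W$ is a measurable map $y$ from $W$ to a finite set; equivalently, it is a labeled finite partition. The \emph{name} of a point $w$ is the function $\hat{y}(w) : g \mapsto y(g^{-1} \cdot w)$, and the \emph{law} of $y$ is the distribution of $\hat{y}$. We set $\dist(y, y') = \PP(y \neq y')$. For vector-valued $y$ and $Y \subseteq W$ we write
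$$\|y\| = \PP(y \neq 0), \qquad \|y\|_Y = \PP(y \neq 0 \mid Y).$$
A \emph{path} is a family of observables $(y^t)_{0 \leq t \leq \tau}$ which is continuous for $\dist$. We write $\sH(y)$ for Shannon entropy and $\ks(g, y)$ for the Kolmogorov--Sinai entropy of $y$ under a single $g \in G$.

\begin{lem} \label{LEM ENTROPY}
Let $y$ be an observable on a Bernoulli shift, and let $g_1, \ldots, g_r$ freely generate a subgroup of $G$. Then
$$(r - 1) \cdot \sH(y) \leq \sum_{i = 1}^r \ks(g_i, y).$$
\end{lem}

\begin{proof}
The subgroup also acts as a Bernoulli shift. By \cite{B10c}, the factor generated by any observable $y'$ has non-negative f-invariant. In particular
\begin{equation} \label{EQN BOWEN}
(2r - 1) \cdot \sH(y') \leq \sum_{i=1}^r \sH(y', y' \circ g_i^{-1}).
\end{equation}
(The case of an arbitrary base follows from that of a finite base by approximating $y'$.)

For finite $B \subseteq G$ let $\sH(B)$ be the entropy of the restriction of $\hat{y}$ to $B$. Fix $l$, and set $B_i = \{g_i^{-j} : 0 \leq j \leq l\}$, $B = \bigcup_i B_i$, and $\delta_i = \sH(B_i) - \sH(B_i \setminus \{1\})$. We reveal $B \cup g_i B$ in three steps: first $B$, then $g_i$, then the rest of $g_i B$. Since $g_i B_i \setminus \{g_i\} \subseteq B$, this gives
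$$\sH(B \cup g_i B) \leq \sH(B) + \delta_i + \big( \sH(B) - \sH(B_i) \big).$$
Applying (\ref{EQN BOWEN}) to the restriction of $\hat{y}$ to $B$, we obtain $\sum_i \sH(B_i) - \sH(B) \leq \sum_i \delta_i$. The left side is at least $(r-1) \sH(y)$, because every $B_i$ contains $1$. Finally $\delta_i \to \ks(g_i, y)$ as $l \to \infty$.
\end{proof}

We fix an auxiliary action which will supply all of our combinatorial structure. Give the elements of $G$ independent uniform labels in $[0,1]$, and call $g$ a \emph{marker} if its label exceeds all other labels within distance $10$ in the left-invariant word metric. Let $\nu$ be the distribution of the set of markers, and let $\Omega$ be the action on $(2^G, \nu)$. Put $o(\omega) = \omega(1)$ and $U_* = \{o = 1\}$. Since $\Omega$ is a non-trivial Bernoulli factor, every $g \neq 1$ acts on it as a mixing transformation, and so the action is essentially free. We use two standard facts.
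\begin{itemize}
\item If $\nu(B) \leq \nu(B')$, then there is a measure preserving injection $B \to B'$ which moves each point within its orbit. We call such a map a \emph{transport}.
\item For $g \neq 1$ and $N \geq 1$, there is $Y \subseteq \Omega$ whose first return time under $g$ takes only the values $N$ and $N + 1$ \cite{Al79}. The $g$-orbits are thus cut into intervals beginning at the points of $Y$. We call these intervals \emph{$(g, N)$-blocks} and call $Y$ their \emph{base}. Note that $\nu(Y) \leq 1/N$.
\end{itemize}
Sets, blocks, transports, and the observable $o$ lift to every extension of $\Omega$, and we keep the same notation for the lifts. A \emph{Bernoulli cover} is a Bernoulli shift together with a factor map onto $\Omega$. We stress that this factor map is arbitrary.

An \emph{environment} is an observable $e$, with a specified law, having $o$ as one of its components. Let $V$ and $V'$ be finite vector spaces. A \emph{code over $e$} is a measurable function $C$ assigning to almost every name of $e$ a linear map $V^G \to V'$ which depends on only finitely many coordinates. On any action carrying $e$, it transforms $V$-valued observables into $V'$-valued observables by the rule
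$$(C_e y)(w) = C(\hat{e}(w))(\hat{y}(w)).$$
We omit the subscript when only one copy of $e$ is under discussion. Sums and compositions of codes are codes.

\begin{lem} \label{LEM CONT}
Let $C$ be a code over $e$ and let $\epsilon > 0$. There is $\eta > 0$ such that on every action, for all observables $e, e'$ having the specified law and all $y$:
\begin{enumerate}
\item[\rm (i)] if $\|y\| \leq \eta$ then $\|C_e y\| \leq \epsilon$;
\item[\rm (ii)] if $\dist(e, e') \leq \eta$ then $\dist(C_e y, C_{e'} y) \leq \epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $C$ takes countably many values. So there is a finite $B \subseteq G$ such that, outside of a set of names of probability $\epsilon / 3$, the map $C(\hat{e})$ reads only coordinates in $B$ and agrees with a fixed function of the restriction of $\hat{e}$ to $B$. Take $\eta = \epsilon / (3 |B|)$.
\end{proof}

Our first code writes data held on a sparse set across a much larger set. When $K$ is finite, we give $Y \times K$ the product of the normalized measures, and we regard a function $Y \times K \to V$ as a $V^K$-valued observable which is read only on $Y$.

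\begin{lem} \label{LEM SPREAD}
Let $Y, U \subseteq \Omega$ have positive measure, let $K$ be a finite set, and let $V$ be a finite vector space with $|K| \cdot |V| \cdot \nu(Y) \leq \nu(U)$. There is a code $\Sp$ over $o$, whose outputs are $\Z_2$-valued and vanish off $U$, with the following property on every extension of $\Omega$. If the support of $v : Y \times K \to V$ has measure $\delta$, then
$$\tfrac{1}{4} \nu(U) \cdot \delta \leq \|\Sp \, v\| \leq \delta.$$
\end{lem}

\begin{proof}
Let $l$ be the integer part of $\nu(U) / (|K| |V| \nu(Y))$. For each $j \in K$ and each linear functional $f$ on $V$ choose $l$ transports $Y \to U$, in such a way that all of the images are disjoint. Together they cover at least half of $U$. At the image of $y$ under a transport belonging to $(j, f)$, write $f(v(y, j))$. Write $0$ everywhere else. The estimate follows because exactly half of the functionals are non-zero on a given non-zero vector.
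\end{proof}

The second code compresses an observable onto an arbitrarily sparse set. It is far from injective, but on a Bernoulli shift it detects every continuous motion. For the rest of the paper we set $\kappa = \frac{1}{4} \exp(-16)$.

\begin{lem} \label{LEM PARITY}
Let $V$ be a finite vector space, let $Y \subseteq \Omega$ have positive measure, and let $\epsilon > 0$. There is a code $P$ over $o$, from $V$-valued observables to $V$-valued observables vanishing off $Y$, with the following property. If $(y^t)$ is a path on a Bernoulli cover with $y^0 = 0$ and $\|P y^t\|_Y < \kappa$ for all $t$, then $\|y^t\| < \epsilon$ for all $t$.
\end{lem}

\begin{proof}
For an integer $r$ put $N = \lceil r / \nu(Y) \rceil$ and $\delta = \exp(-16) / N$. Fix $r$ so large that $\delta < \epsilon$ and $\log(1 / \delta) \leq r$. Choose $g_1, \ldots, g_r$ freely generating a subgroup of $G$, and choose $(g_i, N)$-blocks for each $i$. The measures of the $r$ bases sum to at most $\nu(Y)$, so we can transport the bases to disjoint subsets of $Y$. This assigns a point of $Y$ to each block. Let $P y$ at that point be the sum of $y$ over the block, and let $P y$ vanish elsewhere.

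By the intermediate value theorem, it is enough to show that $\|y\| = \delta$ implies $\|P y\|_Y \geq \kappa$. Let $D = \{y \neq 0\}$, let $T_i$ be the first return time to $D$ under $g_i$, and let $q_i = \PP(T_i \leq N \mid D)$. By Kac's lemma $T_i$ has mean $1 / \delta$ on $D$. A positive integer random variable with mean at most $m$ has entropy at most $1 + \log m$. So, separating the cases $T_i \leq N$ and $T_i > N$, the entropy of $T_i$ on $D$ is at most
$$\log 2 + q_i \log N + (1 - q_i) \Big( 1 + \log \frac{1}{\delta (1 - q_i)} \Big) \leq \log(1 / \delta) - 16 q_i + 3.$$
By Abramov's formula, $\ks(g_i, 1_D)$ is at most $\delta$ times this quantity. Since $\sH(1_D) \geq \delta \log(1 / \delta)$, Lemma \ref{LEM ENTROPY} yields
$$16 \sum_{i=1}^r q_i \leq \log(1 / \delta) + 3 r \leq 4 r.$$

If a point of $D$ shares its $(g_i, N)$-block with another point of $D$, then its forward or its backward return time is at most $N$. Hence the points of $D$ which are alone in their $(g_i,N)$-block have measure at least $(1 - 2 q_i) \delta$. The sum of $y$ over such a block is non-zero. Therefore
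$$\|P y\| \geq \sum_{i=1}^r (1 - 2 q_i) \delta \geq \frac{r \delta}{2} \geq \kappa \cdot \nu(Y),$$
where the last step uses $N \leq 2 r / \nu(Y)$.
\end{proof}

The previous lemma treats the environment as fixed, but along the paths we care about the environment moves as well. The next lemma provides one bit per point which holds an environment still, to any desired accuracy. Note that if $(e^t)$ is a path of observables with a common law, then any finite-valued measurable function of $\hat{e}^t$ is again a path. This follows by approximating the function by one of finitely many coordinates.

\begin{lem} \label{LEM FREEZE}
Let $U \subseteq \Omega$ have positive measure and set $c = \kappa \cdot \nu(U) / 20$. There is $\eta_U > 0$ such that for every environment $e$ and every $\eta > 0$ there is a measurable function $h$ of $\hat{e}$, with values in $\Z_2$ and vanishing off $U$, having the following property. Let $(e^t)$ be a path on a Bernoulli shift such that each $e^t$ has the law of $e$, and let $o^t$ and $h^t$ be computed from $e^t$. If
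$$\dist(o^t, o^0) \leq \eta_U \quad \text{and} \quad \dist(h^t, h^0) \leq 2 c \quad \text{for all } t,$$
then $\dist(e^t, e^0) \leq \eta$ for all $t$.
\end{lem}

\begin{proof}
Choose $Y$ with $0 < 4 \nu(Y) \leq \nu(U)$. Let $\Theta = \Sp \circ P$, where Lemmas \ref{LEM SPREAD} and \ref{LEM PARITY} are applied with $V = \Z_2^2$, $|K| = 1$, and $\epsilon = c$. Since $16 c / \nu(U) < \kappa$, every path on a Bernoulli cover with $y^0 = 0$ satisfies
\begin{equation} \label{EQN THETA}
\|\Theta y^t\| \leq 4 c \text{ for all } t \quad \Longrightarrow \quad \|y^t\| < c \text{ for all } t.
\end{equation}
Let $\eta_U$ be given by Lemma \ref{LEM CONT} for the code $\Theta$ and the error $2 c$.

Now fix $e$ and $\eta$. On a Bernoulli shift, the representation of $G$ on the mean zero functions is a multiple of the regular representation. By Kesten's theorem \cite{Ke59} there is a probability measure on $G$, with finite support $B$, whose averaging operator on these functions has norm less than $\sqrt{\eta / 2}$. Chebyshev's inequality, applied to the average of $1_D$, shows that
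\begin{equation} \label{EQN EXPAND}
\PP(D) > \eta \quad \Longrightarrow \quad \PP \Big( \bigcup_{g \in B} g \cdot D \Big) > \frac{1}{2}.
\end{equation}
List all of the $\Z_2$-valued functions of the restriction of $\hat{e}$ to $B$ as $f_1, \ldots, f_l$. Define $h_0 = 0$, $h_j = \Theta(h_{j-1}, f_j)$, and $h = h_l$.

Consider a path as in the statement, and make the Bernoulli shift into a Bernoulli cover by means of $o^0$. Suppose that $\dist(h_j^t, h_j^0) \leq 2 c$ for all $t$. By the choice of $\eta_U$, the observable $\Theta_{o^0}(h_{j-1}^t, f_j^t)$ stays within $4 c$ of $h_j^0$. So (\ref{EQN THETA}) shows that $h_{j-1}^t$ and $f_j^t$ stay within $c$ of their initial values. By downward induction, $\dist(f_j^t, f_j^0) \leq c$ for all $j$ and $t$. Two distinct patterns on $B$ are separated by exactly half of the $f_j$'s. Averaging over $j$, we find that $\hat{e}^t$ and $\hat{e}^0$ differ on $B$ with probability at most $2 c < 1/2$. Now apply (\ref{EQN EXPAND}) to $D = \{e^t \neq e^0\}$.
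\end{proof}

\section{Keys} \label{SEC KEYS}

Fix integers $N \geq d \geq 2$ and $(a, N)$-blocks with base $Y$. Write $[w]$ for the first point of the block containing $w$. For $0 \leq i < d$ define $\phi_i : Y \to Y$ by
$$\phi_i(y) = [b a^i \cdot y].$$
Each orbit, with the edges $\{w, a \cdot w\}$ and $\{w, b \cdot w\}$, is a tree, and it remains a tree when the blocks are contracted. Distinct pairs $(y, i)$ correspond to distinct $b$-edges. Thus the edges $\{y, \phi_i(y)\}$ are distinct and form a forest.

Although this forest becomes very sparse as $N$ grows, it mixes well on every Bernoulli cover.

\begin{lem} \label{LEM MIX}
On a Bernoulli cover, let $\xi$ be a measurable function on $Y$ taking at most $q$ values, and let $\pi$ be its distribution. Choose $y \in Y$ and $0 \leq i < d$ independently and uniformly. Then the distribution of $(\xi(y), \xi(\phi_i(y)))$ is within $2 \sqrt{\log(2 q) / d}$ of $\pi \times \pi$ in total variation.
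\end{lem}

\begin{proof}
Extend $\xi$ to be constant on blocks. The distribution $\pi'$ of the extension is within $1 / N$ of $\pi$. Set $J = \bigcup_{i < d} a^i \cdot Y$ and $\alpha = (\xi, 1_J)$. The values of $\alpha$ along a block can be chosen in at most $2 q$ ways, so $\ks(a, \alpha) \leq \log(2 q) / N$. Since $\ks(b, \alpha) \leq \sH(\alpha \circ b \mid \alpha)$, Lemma \ref{LEM ENTROPY} bounds the mutual information:
$$I(\alpha ; \xi \circ b) \leq I(\alpha ; \alpha \circ b) \leq \sH(\alpha) - \ks(b, \alpha) \leq \log(2 q) / N.$$
The left side is the average, over the values of $\alpha$, of the relative entropy of the conditional distribution of $\xi \circ b$ with respect to $\pi'$. The values of $\alpha$ which occur on $J$ contribute $\PP(J)$ times the relative entropy of the distribution in the statement with respect to $\pi \times \pi'$. As $\PP(J) \geq d / (2 N)$, this relative entropy is at most $2 \log(2 q) / d$. By Pinsker's inequality, the distance to $\pi \times \pi$ is at most $\sqrt{\log(2 q) / d} + 1 / N$.
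\end{proof}

Let $k$ be an odd prime and $K = \Z / k \Z$. Suppose that an extension of $\Omega$ carries labels $\beta(y, i) \in K$ for $y \in Y$ and $i < d$. A \emph{key} for $\theta \in K$ is a measurable function $x : Y \to K$ such that
\begin{equation} \label{EQN KEY}
x(\phi_i(y)) = x(y) + \beta(y, i) - \theta
\end{equation}
for almost every $(y, i)$. If (\ref{EQN KEY}) holds with probability at least $0.99$, we call $x$ an \emph{approximate key}.

Define maps of $Y \times K$ by
$$\phi_i^\theta(y, j) = (\phi_i(y), \ j + \beta(y, i) - \theta).$$
Given $R$, let $I$ be the set of words of length at most $R$ in the letters $0, \ldots, d-1$, including the empty word. For $z : Y \times K \to V$ define $Q_\theta z : Y \times K \to V^I$ by letting its coordinate at the word $i_1 \cdots i_r$ be $z \circ \phi_{i_r}^\theta \circ \cdots \circ \phi_{i_1}^\theta$. This is a code over $(o, \beta)$.

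If $x$ is a key for $\theta$, then the graph of $x$ and its complement are both preserved by every $\phi_i^\theta$. So if $z$ is supported on that graph then so is $Q_\theta z$, and its support has measure at most $1 / k$. Clause (ii) below is a converse to this observation.

\begin{lem} \label{LEM KEYS}
For every odd prime $k$ and every $0 < \rho < 1$ there are $d$ and $R$ such that the following hold for all $N \geq d$, on every Bernoulli cover, and for all measurable labels $\beta$.
\begin{enumerate}
\item[\rm (i)] At most one $\theta \in K$ has an approximate key.
\item[\rm (ii)] Suppose that $z(y, \cdot) \neq 0$ for at least a proportion $\rho$ of the points $y \in Y$, and that the support of $Q_\theta z$ has measure less than $1/2$. Then $\theta$ has an approximate key, and $z(y, j)$ is not a function of $y$ alone.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\epsilon = \rho / 1000$. Choose $R \geq k / \epsilon$, and choose $d$ so that the error in Lemma \ref{LEM MIX} is at most $\epsilon$ when $q = k + 1$.

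(i). Let $x$ and $x'$ be approximate keys for $\theta \neq \theta'$, and put $\xi = x - x'$. Then $\xi(\phi_i(y)) - \xi(y) = \theta' - \theta$ with probability at least $0.98$. The difference of two independent copies of $\xi$ has a symmetric distribution, and $k$ is odd, so it equals $\theta' - \theta$ with probability at most $1/2$. This contradicts Lemma \ref{LEM MIX}.

(ii). Let $D_0$ be the support of $z$ and set $D_{r+1} = D_r \cup \bigcup_i (\phi_i^\theta)^{-1}(D_r)$. Then $D_R$ is the support of $Q_\theta z$. Each fiber $D_r(y) \subseteq K$ can grow at most $k$ times. So there is $r < R$ such that $D_{r+1}(y) = D_r(y)$ for all but a proportion $\epsilon$ of the points $y$. For the non-exceptional $y$ we have
\begin{equation} \label{EQN INCL}
D_r(\phi_i(y)) \subseteq D_r(y) + \beta(y, i) - \theta \qquad \text{for all } i < d.
\end{equation}
Put $\xi(y) = |D_r(y)|$. By (\ref{EQN INCL}), $\xi(y) < \xi(\phi_i(y))$ has probability at most $\epsilon$. By Lemma \ref{LEM MIX} and symmetry, two independent copies of $\xi$ differ with probability at most $4 \epsilon$. Hence $\xi$ takes some value $l$ with probability at least $1 - 4 \epsilon$.

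Our first assumption rules out $l = 0$, and our second rules out $l = k$. If $z$ were a function of $y$ alone then every fiber of $D_r$ would be empty or full, so this is not the case. Since $k$ is prime, we may define
$$x(y) = l^{-1} \sum_{j \in D_r(y)} j \in K.$$
By Lemma \ref{LEM MIX} again, with probability at least $1 - 10 \epsilon$ the inclusion (\ref{EQN INCL}) holds and both of its sides have $l$ elements. In that event the two sides are equal, and (\ref{EQN KEY}) follows.
\end{proof}

\section{Construction of the processes} \label{SEC PROOF}

Put $A = \Z_2^3$. For $m \geq 2$ fix $U_m \subseteq \Omega$ with $\nu(U_m) = 2^{-m-2} \nu(U_*)$, and set $c_m = \kappa \cdot \nu(U_m) / 20$. We write $2^n$ also for the set of binary words of length $n$. For a non-empty word $s$, let $s^-$ be $s$ with its last letter removed. Let $s_n^*$ be the word $0^{n-1} 1$.

For each \emph{level} $n \geq 1$ we use a copy of the structure of Section \ref{SEC KEYS}, marked with the subscript $n$. Its parameters are chosen in the following order. First comes an odd prime $k_n > 2^n$, larger than the previous primes and subject to condition $(*)$ below, which refers only to earlier levels. Next, $d_n$ and $R_n$ are given by Lemma \ref{LEM KEYS} for $k_n$ and $\rho_n = \kappa \cdot 2^{-n-3}$. Last comes $N_n \geq \max(d_n, 10 N_{n-1})$, where $N_0 = 1$, so large that
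\begin{equation} \label{EQN ROOM}
\frac{k_n \cdot |A|^{2^{n+1} |I_n|}}{N_n} \leq \nu(U_{n+1}) \qquad \text{and} \qquad \frac{k_n (d_n + 9 n 2^n)}{N_n} \leq 2^{-n-1} \nu(U_*).
\end{equation}
Fix distinct elements $\theta_s \in K_n$ for $s \in 2^n$. A key for $s$ means a key for $\theta_s$ at level $n$, and $Q_s$ means $Q_{\theta_s}$.

We specify the joint law of the labels as follows. Given $\hat{o}$, all of the labels $\beta_n(y, i)$, for all $n$ and all $y \in Y_n$ in the orbit, are independent and uniform. The observable $\beta_n$ vanishes off $Y_n$. We put $e_n = (o, \beta_1, \ldots, \beta_n)$, and we call $(o, \beta_1, \beta_2, \ldots)$ the \emph{full environment}.

For $n \geq 2$, a \emph{share system} at level $n$ is a family $z = (z_s, z_s')_{s \in 2^n}$ of measurable functions $z_s : Y_n \times K_n \to A$ and $z_s' : Y_{n-1} \times K_{n-1} \to A$ satisfying
\begin{equation} \label{EQN LINK}
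\sum_{j \in K_{n-1}} z_s'(y', j) = \sum_{j \in K_n} z_s([y']_n, j) \qquad \text{for all } y' \in Y_{n-1}.
\end{equation}
We record $z$ as a single observable, leaving out the entries $z_s'(y', 0)$ since (\ref{EQN LINK}) determines them. With this convention every observable with values in the appropriate vector space specifies a share system, the entries $z_s$ being read only on $Y_n$ and the entries $z_s'$ only on $Y_{n-1}$. In the share systems which we construct, the unread entries are $0$. We say that $z$ \emph{uses only} $\Sigma \subseteq 2^n$ if $z_s$ and $z_s'$ vanish for $s \notin \Sigma$.

We need three codes over $e_n$. The first adds up the shares:
$$(M_n z)(y) = \sum_{s \in 2^n} \sum_{j \in K_n} z_s(y, j) \quad \text{for } y \in Y_n, \qquad M_n z = 0 \text{ off } Y_n.$$
The second turns a function $p : Y_n \to A$ into the share system $\sigma_n p$ which uses only $s = s_n^*$ and has $z_s(y, j) = p(y)$ and $z_s'(y', j) = p([y']_n)$ for all $j$. As $k_n$ and $k_{n-1}$ are odd, (\ref{EQN LINK}) holds and $M_n \sigma_n p = p$. The third, defined for $2 \leq m \leq n$, is the $\Z_2^2$-valued code
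$$\Gamma_{m,n} z = \Big( \Sp \big( (Q_s z_s)_{s \in 2^n} \big), \ \Sp \big( (Q_{s^-} z_s')_{s \in 2^n} \big) \Big).$$
Here the two codes $\Sp$ come from Lemma \ref{LEM SPREAD}, for $Y_n \times K_n$ and $Y_{n-1} \times K_{n-1}$ respectively, and both write on $U_m$. They exist by (\ref{EQN ROOM}).

\begin{lem} \label{LEM SHARES}
Let $2 \leq m \leq n$, and work on an action carrying $e_n$.
\begin{enumerate}
\item[\rm (i)] Suppose that $s \in 2^n$ and $s^-$ have keys. Then there is a linear map $\lambda$, defined block by block from the keys, taking functions $p : Y_n \to A$ to share systems using only $s$, such that $M_n \lambda p = p$ and $\|\Gamma_{m,n} \lambda p\| \leq 2 / k_{n-1}$ for all $p$.
\item[\rm (ii)] On a Bernoulli cover, if $\|p\|_{Y_n} \geq \kappa / 2$ then $\|\Gamma_{m,n} \sigma_n p\| \geq \nu(U_m) / 8$.
\item[\rm (iii)] On a Bernoulli cover, suppose that $z$ uses only $\Sigma$, that $\|M_n z\|_{Y_n} \geq \kappa / 2$, and that $\|\Gamma_{m,n} z\| < \nu(U_m) / 8$. Then there is $s \in \Sigma$ such that $s$ and $s^-$ both have approximate keys.
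\end{enumerate}
\end{lem}

\begin{proof}
(i). Let $x$ and $x'$ be the keys. Define $\lambda p$ by $z_s(y, x(y)) = p(y)$ and $z_s'(y', x'(y')) = p([y']_n)$, with all other entries $0$. Then $Q_s z_s$ and $Q_{s^-} z_s'$ are supported on the graphs of $x$ and $x'$. So Lemma \ref{LEM SPREAD} gives $\|\Gamma_{m,n} \lambda p\| \leq 1 / k_n + 1 / k_{n-1}$.

(ii). Put $s = s_n^*$. The component $z_s$ of $\sigma_n p$ is a function of $y$ alone. By Lemma \ref{LEM KEYS}(ii) the support of $Q_s z_s$ has measure at least $1/2$. Now apply Lemma \ref{LEM SPREAD}.

(iii). There is $s \in \Sigma$ for which $\sum_j z_s(y, j) \neq 0$ on at least a proportion $\kappa \cdot 2^{-n-1} \geq \rho_n$ of $Y_n$. Since $N_n \geq 10 N_{n-1} \geq 100$, the numbers of points of $Y_{n-1}$ in any two blocks of level $n$ differ by a factor of at most $2$. So by (\ref{EQN LINK}), $z_s'(y', \cdot) \neq 0$ on at least a proportion $\kappa \cdot 2^{-n-2} = \rho_{n-1}$ of $Y_{n-1}$. By Lemma \ref{LEM SPREAD}, the supports of $Q_s z_s$ and $Q_{s^-} z_s'$ both have measure less than $1/2$. Apply Lemma \ref{LEM KEYS}(ii) at levels $n$ and $n - 1$.
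\end{proof}

For each $m \geq 2$ we now build a \emph{chain} of equations, with one equation for each of the levels $n = m, m + 2, m + 4, \ldots$. When $m$ is fixed we drop it from the notation, writing $U$, $c$, and $\Gamma_n$. For each level $n$ of the chain we choose the following objects in turn.
\begin{itemize}
\item $P_n$ is the code of Lemma \ref{LEM PARITY} for $V = A$, $Y = Y_n$, and $\epsilon = c$.
\item $E_n$ is the code on $A$-valued observables defined by $E_{m-2} = \id$ and
$$E_n y = E_{n-2} \big( y + (0, \Gamma_n \sigma_n P_n E_{n-2} y) \big).$$
Here $A = \Z_2 \times \Z_2^2$. Note that $E_n$ leaves the first coordinate unchanged.
\item $\eta_n \in (0, 1/n]$ satisfies Lemma \ref{LEM CONT}, with error $\min(c, \kappa \cdot \nu(Y_n) / 4)$, for each of the three codes $M_n$, $P_n$, and $(h, z) \mapsto E_{n-2}(h, \Gamma_n z)$ over $e_n$.
\item $h_n$ is the function of $\hat{e}_n$ given by Lemma \ref{LEM FREEZE} for $U$ and $\eta_n$.
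\end{itemize}
The unknowns of the chain are an $A$-valued observable $u$ vanishing off $U$ and a share system $z_n$ for each level $n$ of the chain. The equations are
\begin{equation} \label{EQN MAIN}
M_n z_n = P_n \big( u + E_{n-2}(h_n, \Gamma_n z_n) \big).
\end{equation}
The purpose of $E_{n-2}$ is to let us adjust $u$ at level $n$ while keeping the earlier equations solved. The next lemma shows that it does not conceal any motion.

\begin{lem} \label{LEM E}
Let $(y^t)$ be a path of $A$-valued observables with $y^0 = 0$, on a Bernoulli cover carrying the full environment. If $\|E_n y^t\| \leq 4 c$ for all $t$, then $\|y^t\| \leq 4 c$ for all $t$.
\end{lem}

\begin{proof}
We use induction along the chain, the case $n = m - 2$ being trivial. By the inductive hypothesis,
$$\| y^t + (0, \Gamma_n \sigma_n P_n E_{n-2} y^t) \| \leq 4 c$$
for all $t$. Let $[0, \tau']$ be the longest initial interval on which $\|y^t\| \leq 5 c$. On this interval $\|\Gamma_n \sigma_n P_n E_{n-2} y^t\| \leq 9 c < \nu(U) / 8$. So $\|P_n E_{n-2} y^t\|_{Y_n} < \kappa$ by Lemma \ref{LEM SHARES}(ii), and then $\|E_{n-2} y^t\| < c$ by Lemma \ref{LEM PARITY}. A second use of the inductive hypothesis gives $\|y^t\| \leq 4 c$ on $[0, \tau']$. By continuity, $[0, \tau']$ is the entire domain of the path.
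\end{proof}

Any finite number of the equations (\ref{EQN MAIN}) can be solved explicitly. Let $l \in \{m - 2, m, m+2, \ldots\}$. The \emph{inputs at stage $l$} are an $A$-valued observable $v$ vanishing off $U$, and share systems $\zeta_m, \zeta_{m+2}, \ldots, \zeta_l$ with $M_n \zeta_n = 0$. Starting from $\Phi_{m-2} = \id$, define affine maps
\begin{align*}
Z_n(y) & = \zeta_n + \sigma_n P_n \Phi_{n-2}(y), \\
F_n(y) & = y + (h_n, \Gamma_n Z_n(y)), \\
\Phi_n & = \Phi_{n-2} \circ F_n.
\end{align*}
By induction, the linear part of $\Phi_n$ is $E_n$. Now set $v_l = v$ and work downward, putting $z_n = Z_n(v_n)$ and $v_{n-2} = F_n(v_n)$. Finally put $u = v_{m-2}$. We call $(u, z_m, \ldots, z_l)$ the \emph{outputs at stage $l$}. For each level $n \leq l$ of the chain we have
$$u = \Phi_{n-2}(v_{n-2}) = \Phi_{n-2}(v_n) + E_{n-2}(h_n, \Gamma_n z_n), \qquad M_n z_n = P_n \Phi_{n-2}(v_n).$$
As we are in characteristic two, the outputs satisfy (\ref{EQN MAIN}) for $n \leq l$.

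With the $\zeta_n$'s fixed, the outputs are an affine function of $v$ whose linear part is a code involving only levels up to $l$. So by Lemma \ref{LEM CONT}(i) we may impose the remaining condition on the primes.
\begin{enumerate}
\item[$(*)$] The prime $k_{l+1}$ is so large that, in each of the finitely many chains having a stage $l$, changing $v$ on a set of measure at most $2 / k_{l+1}$ changes the outputs at stage $l$ on a set of measure at most $2^{-l}$.
\end{enumerate}
Level $l + 2$ will change $v$ by at most $2 / k_{l+1}$. This is the reason that each chain skips every other level.

Nothing so far depends on a set of words. Now fix $S \subseteq 2^{<\omega}$ and define
$$\Sigma_{m,n} = \{s \in 2^n : s \text{ has at least } m \text{ initial segments in } S\} \cup \{s_n^*\}.$$
Let $W_0$ be an action carrying the full environment. We call inputs on $W_0 \times [0,1]^G$ \emph{standard} if, given the point of $W_0$, their names are independent and are Haar distributed on the following compact groups. For $v$, the group consists of the $A$-valued functions on the orbit which vanish off $U$. For $\zeta_n$, it consists of the share systems on the orbit which use only $\Sigma_{m,n}$ and lie in the kernel of $M_n$.

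These groups depend only on $\hat{o}$, and they are products of finite groups indexed by points or by blocks. Thus standard inputs exist at every stage, and the joint law of the full environment and the resulting outputs does not depend on $W_0$. The role of the keys is to let us pass from one stage to the next by a small change.

\begin{prop} \label{PROP STEP}
Fix a chain, let $(v, \zeta_m, \ldots, \zeta_l)$ be standard inputs at stage $l$, and put $n = l + 2$. Suppose that for some $s \in \Sigma_{m,n}$ both $s$ and $s^-$ have keys on $W_0$. Then, using additional independent i.i.d.\ variables, one can construct standard inputs at stage $n$ whose outputs $(u, z_m, \ldots, z_l)$ are within $2^{-l}$ of the outputs at stage $l$.
\end{prop}

\begin{proof}
Let $\lambda$ be given by Lemma \ref{LEM SHARES}(i). Use the new variables to choose a Haar distributed element $r$ of the group of all share systems using only $\Sigma_{m,n}$. Define
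$$v' = v + (h_n, \Gamma_n r), \qquad p = P_n \Phi_l(v'), \qquad \zeta_n = (r + \lambda M_n r) + (\lambda + \sigma_n) p.$$
Condition on the point of $W_0$. Since $v'$ is the translate of $v$ by a function of $r$, the names of $v', \zeta_m, \ldots, \zeta_l, r$ are independent and Haar distributed. The map $r \mapsto r + \lambda M_n r$ is a projection onto the group prescribed for $\zeta_n$. The term $(\lambda + \sigma_n) p$ lies in that group and is a function of $v', \zeta_m, \ldots, \zeta_l$. Hence $(v', \zeta_m, \ldots, \zeta_n)$ are standard inputs at stage $n$.

For these inputs we have $Z_n(v') = \zeta_n + \sigma_n p = r + \lambda(M_n r + p)$, and therefore
$$F_n(v') = v + \big( 0, \Gamma_n \lambda (M_n r + p) \big).$$
So $\dist(F_n(v'), v) \leq 2 / k_{l+1}$. The new outputs $(u, z_m, \ldots, z_l)$ are the outputs at stage $l$ with $v$ replaced by $F_n(v')$, and $(*)$ finishes the proof.
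\end{proof}

We can now define $\mu_S$. Because the edges at each level form a forest, the solutions of (\ref{EQN KEY}) on an orbit form a coset of a compact group. Given the full environment, choose a Haar distributed solution for every non-empty word $s$, independently. The resulting joint law is invariant, so it defines an action $W_0$ on which every word has a key. (By Lemma \ref{LEM KEYS}(i), this $W_0$ is not a Bernoulli factor.)

Apply Proposition \ref{PROP STEP} repeatedly in every chain, using independent variables for distinct chains. The outputs are Cauchy. Their limits, which we denote $u_m$ and $z_{m,n}$, satisfy all of the equations (\ref{EQN MAIN}) by Lemma \ref{LEM CONT}(i), and $z_{m,n}$ uses only $\Sigma_{m,n}$. Let $X_S$ be the factor generated by the full environment and all of the $u_m$ and $z_{m,n}$.

The action $X_S$ has a two-piece generator. Indeed, each $u_m$ consists of three bits on $U_m$, while the labels and shares attach at most $k_n (d_n + 9 n 2^n)$ bits to each point of $Y_n$. By (\ref{EQN ROOM}), the total density of all of these bits is less than $\nu(U_*)$. Using transports which do not depend on $S$, move them to disjoint subsets of $U_*$ and fill the remainder with $0$. Now every marker carries one bit. For each marker $g$, write $1$ at $g$ and at $g a$, and write its bit at $g a^3$. Write $0$ at all other elements of $G$. The markers are exactly the elements $g$ with a $1$ at both $g$ and $g a$. So the resulting binary name determines $\hat{o}$, and hence all of the data. We let $\mu_S \in \Prob_G(2^G)$ be its distribution.

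\begin{lem} \label{LEM LIMIT}
The map $S \mapsto \mu_S$ is continuous, and each $\mu_S$ is a $\bar{d}$-limit of Bernoulli factors.
\end{lem}

\begin{proof}
Define $\mu_S^l$ in the same way as $\mu_S$, but stop each chain at its last stage not exceeding $l$ and set the missing data equal to $0$. Its definition requires only the full environment and standard inputs, so $\mu_S^l$ is a Bernoulli factor. It depends only on the words in $S$ of length at most $l$. In the construction above each bit of data converges as $l \to \infty$, at a rate independent of $S$, and the bits are supported on fixed sets of summable measure. So $\mu_S^l \to \mu_S$ in $\bar{d}$, uniformly in $S$.
\end{proof}

\begin{prop} \label{PROP YES}
If some $\gamma \in 2^\N$ has infinitely many initial segments in $S$, then $\mu_S$ is a Bernoulli factor.
\end{prop}

\begin{proof}
Let $W_0$ be a Bernoulli shift carrying $o$ together with i.i.d.\ uniform $K_n$-valued observables $x_n$, all of these processes being independent. Write $\gamma|n$ for the initial segment of length $n$, and define
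$$\beta_n(y, i) = x_n(\phi_i(y)) - x_n(y) + \theta_{\gamma|n} \qquad (y \in Y_n, \ i < d_n).$$
Differences of i.i.d.\ uniform variables along the edges of a forest are i.i.d.\ uniform. So $W_0$ carries the full environment, and $x_n$ is a key for $\gamma|n$.

For each $m$ we have $\gamma|n \in \Sigma_{m,n}$ for all large $n$. Start the $m$-th chain with standard inputs at a stage beyond all of the exceptions, and apply Proposition \ref{PROP STEP} from there on, again with independent variables for distinct chains. The outputs converge on the Bernoulli shift $W_0 \times [0,1]^G$. For any finitely many chains at any sufficiently late stages, the joint law of the outputs and the full environment is the same as in the definition of $X_S$. So the limits generate a copy of $X_S$.
\end{proof}

\begin{prop} \label{PROP NO}
If $\mu_S$ is a Bernoulli factor, then some $\gamma \in 2^\N$ has infinitely many initial segments in $S$.
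\end{prop}

\begin{proof}
We may regard the observables of $X_S$ as observables on $[0,1]^G$. Let $W = ([0,1]^3)^G$. For $0 \leq t \leq 1$, let $\pi^t : W \to [0,1]^G$ be the factor map which at each $g \in G$ selects the second coordinate if the third is less than $t$, and selects the first coordinate otherwise. For every observable $y$ on $[0,1]^G$, the observables $y^t = y \circ \pi^t$ form a path. The correlation of $f \circ \pi^t$ with $f \circ \pi^0$ is at most $1 - t$ for every non-constant $f \in L^2$. In particular, $\dist(o^t, o^0) > 0$ when $t > 0$.

We make $W$ into a Bernoulli cover, and equip it with the full environment, by means of $\pi^0$. The sets $Y_n$, the approximate keys, and the codes applied on $W$ below all refer to this environment. We write $\Delta y = y^t - y^0$.

\underline{Claim}: For each $m$, and for all but finitely many levels $n$ of the $m$-th chain, there is $s \in \Sigma_{m,n}$ such that $s$ and $s^-$ have approximate keys on $W$.

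Fix $m$ and drop it from the notation. Choose $\tau > 0$ so that
$$\|\Delta u\| \leq c \quad \text{and} \quad \dist(o^t, o^0) \leq \eta_U \qquad \text{for } 0 \leq t \leq \tau.$$
Let $n$ be a level for which there is no such $s$. We will show that $\dist(o^\tau, o^0) \leq 1 / n$, which can happen for only finitely many $n$.

On $[0,1]^G$ define $\tilde{u} = u + E_{n-2}(h_n, \Gamma_n z_n)$, so that (\ref{EQN MAIN}) reads $M_n z_n = P_n \tilde{u}$. Let $[0, \tau']$ be the longest initial subinterval of $[0, \tau]$ on which $\|\Delta \tilde{u}\| \leq c$. The following estimates hold for all $t \leq \tau'$.

We have $\|\Delta(u + \tilde{u})\| \leq 2 c$, and the first coordinate of $u + \tilde{u}$ is $h_n$. So Lemma \ref{LEM FREEZE} gives
\begin{equation} \label{EQN FROZEN}
\dist(e_n^t, e_n^0) \leq \eta_n.
\end{equation}
The observable $(u + \tilde{u})^t$ is obtained from $h_n^t$ and $z_n^t$ by a code evaluated over $e_n^t$. By (\ref{EQN FROZEN}) and the choice of $\eta_n$, evaluating it over $e_n^0$ instead causes an error of at most $c$. Thus
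$$\|E_{n-2}(\Delta h_n, \Gamma_n \Delta z_n)\| \leq 3 c.$$
Lemma \ref{LEM E} now gives $\|\Gamma_n \Delta z_n\| \leq 4 c < \nu(U) / 8$. The observable $\Delta z_n$ specifies a share system using only $\Sigma_{m,n}$. So by our assumption on $n$ and Lemma \ref{LEM SHARES}(iii),
$$\|M_n \Delta z_n\|_{Y_n} < \kappa / 2.$$
The equation $M_n z_n = P_n \tilde{u}$ holds at time $t$ with both codes evaluated over $e_n^t$. By (\ref{EQN FROZEN}), evaluating them over $e_n^0$ changes each side on at most a proportion $\kappa / 4$ of $Y_n$. Subtracting the equation at time $0$, we find that $\|P_n \Delta \tilde{u}\|_{Y_n} < \kappa$. Therefore $\|\Delta \tilde{u}\| < c$ by Lemma \ref{LEM PARITY}.

The last inequality is strict, so $\tau' = \tau$. Then (\ref{EQN FROZEN}) gives $\dist(o^\tau, o^0) \leq \eta_n \leq 1/n$, and the claim is proved.

The chains $m = 2$ and $m = 3$ together contain all levels $n \geq 2$. So for every large $n$ there is $s_n \in 2^n$ such that $s_n$ and $s_n^-$ have approximate keys. By Lemma \ref{LEM KEYS}(i), at most one word of each length has an approximate key. Hence $s_n^- = s_{n-1}$ for all large $n$, and these words are initial segments of a single $\gamma \in 2^\N$. For each $m$, the claim and the same uniqueness show that $\gamma|n \in \Sigma_{m,n}$ for infinitely many $n$. At most one of the words $s_n^*$ is an initial segment of $\gamma$. So $\gamma$ has at least $m$ initial segments in $S$, and $m$ was arbitrary.
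\end{proof}

It remains to pass from the free group of rank two to the groups which contain it.

\begin{thm} \label{THM MAIN}
Let $G$ be a countable group with a non-abelian free subgroup. There is a continuous map $S \mapsto \mu_S$ from the subsets of $2^{<\omega}$ to $\Prob_G(2^G)$ such that every $\mu_S$ is a $\bar{d}$-limit of Bernoulli factors, and $\mu_S$ is a Bernoulli factor if and only if some infinite binary sequence has infinitely many initial segments in $S$. Consequently the Bernoulli factors form a complete analytic subset of $\Prob_G(2^G)$. In particular, this set is not Borel.
\end{thm}

\begin{proof}
Let $F \leq G$ be free of rank two. For $F$, the required map is provided by Lemma \ref{LEM LIMIT} and Propositions \ref{PROP YES} and \ref{PROP NO}. For $\mu \in \Prob_F(2^F)$ let $\tilde{\mu} \in \Prob_G(2^G)$ be the co-induced measure, under which the restrictions to the left cosets of $F$ are independent copies of $\mu$. The map $\mu \mapsto \tilde{\mu}$ is continuous and does not increase $\bar{d}$. If $\mu$ is a Bernoulli factor, then applying its factor map on each coset shows that $\tilde{\mu}$ is one too. Conversely, a Bernoulli shift over $G$ restricts to a Bernoulli shift over $F$, and $\mu$ is an $F$-factor of $\tilde{\mu}$. So $S \mapsto \tilde{\mu}_S$ has the stated properties.

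The set of Bernoulli factors is analytic, since it is the image of the Polish space of $\{0,1\}$-valued observables on $[0,1]^G$ under the continuous map taking an observable to its law. To a tree $T$ on $\N$ associate the set
$$S(T) = \{0^{n_1} 1 \, 0^{n_2} 1 \cdots 0^{n_j} 1 : (n_1, \ldots, n_j) \in T\}.$$
This assignment is continuous, and some binary sequence has infinitely many initial segments in $S(T)$ if and only if $T$ has an infinite branch. The trees with an infinite branch form a complete analytic set \cite[Theorem 27.1]{K95}, so the Bernoulli factors do as well.
\end{proof}

\section{Consequences for weak and stable isomorphism} \label{SEC COR}

We finish by deducing the two corollaries, beginning with weak isomorphism.

\begin{cor}
Let $G$ be a countable group with a non-abelian free subgroup. The set of $\mu \in \Prob_G(2^G)$ which are weakly isomorphic to the uniform Bernoulli shift $2^G$ is complete analytic.
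\end{cor}

\begin{proof}
The set is analytic, as it is defined by the existence of two factor maps. Let $F \leq G$ be free of rank two. The action $\Omega$ of $F$ is a non-trivial Bernoulli factor, so it has positive sofic entropy by a theorem of Kerr \cite{K14}, and hence positive Rokhlin entropy. An essentially free ergodic action of a non-amenable group with positive Rokhlin entropy factors onto every Bernoulli shift \cite{S20, B19}. Thus every $X_S$ factors onto $2^F$, and after co-induction every $\mu_S$ factors onto $2^G$. Also $2^G$ factors onto every Bernoulli shift over $G$ \cite{B19}. So $\mu_S$ is weakly isomorphic to $2^G$ precisely when it is a Bernoulli factor, and the reduction in Theorem \ref{THM MAIN} applies.
\end{proof}

\begin{cor}
Let $G$ be a countable group with a non-abelian free subgroup. The Bernoulli factors having a two-piece generator fall into uncountably many stable isomorphism classes. In particular, some of them are neither Bernoulli shifts nor direct factors of Bernoulli shifts.
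\end{cor}

\begin{proof}
Identify $2^G \times [0,1]^G$ with $[0,1]$ by a Borel isomorphism. For $\mu \in \Prob_G(2^G)$, the product of $\mu$ with the Bernoulli measure is non-atomic, so its distribution function carries it to Lebesgue measure. This realizes the product action as a point of the Polish space of Lebesgue measure preserving actions of $G$, in a way which is Borel in $\mu$. Isomorphism classes in that space are the orbits of a continuous action of a Polish group \cite{K10}, so they are Borel \cite[Theorem 15.14]{K95}. Hence each stable isomorphism class in $\Prob_G(2^G)$ is Borel. The set of Bernoulli factors is a union of such classes and is not Borel. So it contains uncountably many of them.

Now suppose that $X \times X'$ is a Bernoulli shift. The countably infinite power of $X \times X' \times [0,1]^G$ is isomorphic to $[0,1]^G$, and it is also isomorphic to its own product with $X$. So $X$ is stably isomorphic to the trivial action. Thus the Bernoulli shifts and their direct factors account for only one class.
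\end{proof}

The argument above says nothing about the structure of that one class. We do not know if every non-trivial direct factor of a Bernoulli shift over a free group is itself a Bernoulli shift.

\begin{thebibliography}{99}

\bibitem{Al79}
S. Alpern, \emph{Generic properties of measure preserving homeomorphisms}, in Ergodic Theory (Oberwolfach, 1978), Lecture Notes in Math. 729, Springer, 1979.

\bibitem{A16}
T. Austin, \emph{The geometry of model spaces for probability-preserving actions of sofic groups}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem{ABS23}
T. Austin, L. Bowen, and C. Shriver, \emph{Algebraic dynamical systems from LDPC codes satisfy a strong negation of the weak Pinsker property}, preprint, 2023.

\bibitem{BS18}
\'{A}. Backhausz and B. Szegedy, \emph{On large-girth regular graphs and random processes on trees}, Random Structures Algorithms 53 (2018).

\bibitem{BSV15}
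\'{A}. Backhausz, B. Szegedy, and B. Vir\'{a}g, \emph{Ramanujan graphings and correlation decay in local algorithms}, Random Structures Algorithms 47 (2015).

\bibitem{BM90}
M. Bellare and S. Micali, \emph{Non-interactive oblivious transfer and applications}, in Advances in Cryptology (CRYPTO '89), Lecture Notes in Comput. Sci. 435, Springer, 1990.

\bibitem{B10a}
L. Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. 171 (2010).

\bibitem{B10b}
L. Bowen, \emph{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010).

\bibitem{B10c}
L. Bowen, \emph{The ergodic theory of free group actions: entropy and the f-invariant}, Groups Geom. Dyn. 4 (2010).

\bibitem{B16}
L. Bowen, \emph{Zero entropy is generic}, Entropy 18 (2016).

\bibitem{B19}
L. Bowen, \emph{Finitary random interlacements and the Gaboriau--Lyons problem}, Geom. Funct. Anal. 29 (2019).

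\bibitem{B20}
L. Bowen, \emph{Examples in the entropy theory of countable group actions}, Ergodic Theory Dynam. Systems 40 (2020); arXiv:1704.06349.

\bibitem{CHV20}
E. Cs\'{o}ka, V. Harangi, and B. Vir\'{a}g, \emph{Entropy and expansion}, Ann. Inst. Henri Poincar\'{e} Probab. Stat. 56 (2020).

\bibitem{FRW11}
M. Foreman, D. J. Rudolph, and B. Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. 173 (2011).

\bibitem{G62}
R. G. Gallager, \emph{Low-density parity-check codes}, IRE Trans. Inform. Theory 8 (1962).

\bibitem{GS17}
D. Gamarnik and M. Sudan, \emph{Limits of local algorithms over sparse random graphs}, Ann. Probab. 45 (2017).

\bibitem{K95}
A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{K10}
A. S. Kechris, \emph{Global Aspects of Ergodic Group Actions}, Amer. Math. Soc., 2010.

\bibitem{K14}
D. Kerr, \emph{Bernoulli actions of sofic groups have completely positive entropy}, Israel J. Math. 202 (2014).

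\bibitem{Ke59}
H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem{L17}
R. Lyons, \emph{Factors of IID on trees}, Combin. Probab. Comput. 26 (2017).

\bibitem{NSZ22}
D. Nam, A. Sly, and L. Zhang, \emph{Ising model on trees and factors of IID}, Comm. Math. Phys. 389 (2022).

\bibitem{OA26a}
OpenAI, \emph{The sharp factor-of-IID threshold for the free Ising model on regular trees}, preprint, 2026, github.com/openai/math.

\bibitem{OA26b}
OpenAI, \emph{The free uniform spanning forest is a factor of IID}, preprint, 2026, github.com/openai/math.

\bibitem{O70}
D. Ornstein, \emph{Factors of Bernoulli shifts are Bernoulli shifts}, Advances in Math. 5 (1970).

\bibitem{OW74}
D. Ornstein and B. Weiss, \emph{Finitely determined implies very weak Bernoulli}, Israel J. Math. 17 (1974).

\bibitem{OW87}
D. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987).

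\bibitem{P06}
S. Popa, \emph{Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions}, J. Inst. Math. Jussieu 5 (2006).

\bibitem{S15}
B. Seward, \emph{Ergodic actions of countable groups and finite generating partitions}, Groups Geom. Dyn. 9 (2015); arXiv:1206.6005.

\bibitem{S19}
B. Seward, \emph{Krieger's finite generator theorem for actions of countable groups I}, Invent. Math. 215 (2019).

\bibitem{S20}
B. Seward, \emph{Positive entropy actions of countable groups factor onto Bernoulli shifts}, J. Amer. Math. Soc. 33 (2020).

\bibitem{S22}
B. Seward, \emph{Bernoulli shifts with bases of equal entropy are isomorphic}, J. Mod. Dyn. 18 (2022).

\end{thebibliography}

\end{document}
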